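\documentclass[11pt, onecolumn, final]{IEEEtran}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\OPT{\mathrm{OPT}}

\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{On Metrical Task Systems with Bounded Aspect Ratio - A Penalized Work Function Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study randomized online policies for metrical task systems. Our goal is to determine the optimal competitive ratio in terms of the number of states $n$ and the aspect ratio $\Delta$ of the metric. The worst-case ratio is known to be $\Theta(\log^2 n)$ when $\Delta$ is unrestricted. For $2\le\Delta\le n$, the available bounds are $\Omega(\log n+\log^2\Delta)$ and $O(\log n\cdot\min\{\Delta,\log n\})$. We show that the answer is $\Theta(\log n\cdot\log\Delta)$ throughout this range. First, we present a policy that attains this ratio on every metric space. The policy adds a weak distance penalty to the work function at each scale, and it uses no random tree embedding. Second, we construct unweighted graphs on which no policy does better by more than a constant factor. We also bound the ratio of an individual space by a sum of local entropies. This gives the optimal ratio $\Theta(\log n)$ for the Hamming cube and for bounded-degree expanders, in place of the general bound $O(\log^2 n)$.
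\end{abstract}

\section{Introduction}

The tradeoff between the cost of operating in a poor state and the cost of changing state arises in most online control problems. Borodin, Linial and Saks \cite{BLS} introduced metrical task systems as a general model of this tradeoff. They showed that the deterministic competitive ratio is $2n-1$ on every $n$-point metric, and that the randomized ratio is $\Theta(\log n)$ on the uniform metric. Most later work on randomized policies first replaces the metric by a random tree \cite{Bartal,FRT} and then solves the problem on the tree \cite{BBBT,FM,BCLL,CL}. This led to the $O(\log^2 n)$ bound of Bubeck, Cohen, Lee and Lee \cite{BCLL}. Bubeck, Coester and Rabani \cite{BCR} proved that some metrics require $\Omega(\log^2 n)$, and that all metrics require $\Omega(\log n)$.

In this paper, we ask how the ratio depends on the aspect ratio $\Delta$, which is the largest distance divided by the smallest positive one. The hard metrics of \cite{BCR} have aspect ratio polynomial in $n$. In contrast, a state space made of the configurations of a system usually has a diameter that is only polylogarithmic in the number of configurations. The Hamming cube is the basic example. A small diameter does not help the embedding approach, since expanders have diameter $O(\log n)$ and still require distortion $\Omega(\log n)$ \cite{Bartal}. Treating the metric as uniform gives $O(\Delta\log n)$, which is again $O(\log^2 n)$ for these examples. To the best of our knowledge, nothing better was known for them.

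We first present a policy with competitive ratio $O(\log n\cdot\log\Delta)$ for $2\le\Delta\le n$. At each of $O(\log\Delta)$ scales, the policy selects a random cluster of states and adds a small multiple of the distance from that cluster to the work function. It then occupies a minimizer of the result. The total penalty is $1$-Lipschitz, which keeps the service cost below the offline optimum, up to an additive constant. A cluster is never a hard constraint, so we need no bound on the probability that nearby points are separated. Such bounds are the source of the distortion in a tree embedding.

Second, we prove a matching lower bound for all $2\le\Delta\le n$. In the construction, the square root of the ratio grows by $\Omega(\sqrt K)$ each time the diameter is tripled and the number of points is multiplied by $2^{O(K)}$. Here $K$ is a free parameter.

Finally, we tune the penalties to the geometry of a given space. We obtain the ratio $O(m)$ on the cube $\{0,1\}^m$, and the ratio $O(\Delta\log\delta)$ on every unweighted graph of diameter $\Delta$ and maximum degree $\delta$. The first bound is optimal, and so is the second for bounded-degree expanders.

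The work closest to our upper bound is that of Ebrahimnejad and Lee \cite{EL}, who obtained the ratio $O(\log^2 n)$ without a random embedding. Like them, we work with chains of nearby clusters and choose the cluster centers greedily by volume, a device familiar from the theory of majorizing measures \cite{Talagrand}. Our rule for choosing among clusters is a form of the shifted conditional entropy regularizer of Coester and Lee \cite{CL}, who also use a bounded potential to pay for the shift. Regularized work functions were studied by Abernethy \emph{et al.} \cite{ABBS}. The new ingredient is the system of distance penalties, together with Lemma \ref{localization}.

Our lower bound builds on \cite{BCR}. The recursive series-parallel graphs, the random race between two sides, and the use of an escape price in the induction hypothesis all come from that paper. Races between subspaces also appear in earlier lower bounds, such as \cite{BBM}. We run $K$ successive races on $2^K$ branches at a single scale, and we give a potential argument that adds up their gains.

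Section II describes the model. Section III presents the policy and its analysis. Section IV contains the lower bound and the resulting characterization. Section V treats particular spaces, and Section VI concludes. Two technical proofs are deferred to the appendices.

We write $B(x,r)$ for the closed ball of radius $r$ around $x$. For a point $x$ and sets $P,Q$, the symbols $d(x,P)$ and $d(P,Q)$ denote minimum distances. We let $z_+=\max\{z,0\}$, and a dot denotes a time derivative. All constants hidden in asymptotic notation are absolute.

\section{System Model}

Let $(X,d)$ be a metric space with $n\ge2$ points. We scale it so that the smallest positive distance is $1$, and hence its diameter equals its aspect ratio $\Delta$. The system starts at a given state $x_0$. At time $t=1,\ldots,T$, a task $c_t:X\to\R_+$ is revealed, and the policy then selects a state $x_t$. It pays the \emph{movement cost} $d(x_{t-1},x_t)$ and the \emph{service cost} $c_t(x_t)$. We denote by $\OPT$ the least total cost achievable when all tasks are known in advance.

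\begin{definition}
A randomized online policy is \emph{$r$-competitive} if there is a constant $b$ such that its expected cost is at most $r\cdot\OPT+b$ on every fixed task sequence. Let $\mathcal R(X)$ be the infimum of the achievable values of $r$. Let $\mathcal R(n,\Delta)$ be the supremum of $\mathcal R(X)$ over spaces with at most $n$ points and aspect ratio at most $\Delta$.
\end{definition}

The \emph{work function} is defined by $w_0(x)=d(x_0,x)$ and
\begin{equation}\label{wf}
w_t(x)=\min_{y\in X}\big\{w_{t-1}(y)+c_t(y)+d(y,x)\big\}.
\end{equation}
It satisfies $\min_x w_T(x)=\OPT$. If $g:X\to\R$ is $1$-Lipschitz, then $\min_x\{d(y,x)+g(x)\}=g(y)$. Therefore
\begin{equation}\label{invariance}
\min_x\{w_t(x)+g(x)\}=\min_x\{w_{t-1}(x)+c_t(x)+g(x)\}.
\end{equation}

We use two published bounds, both valid for every $n$-point metric space:
\begin{equation}\label{known}
\mathcal R(X)=O(\log^2 n)\ \ \text{\cite{BCLL}},\qquad \mathcal R(X)=\Omega(\log n)\ \ \text{\cite{BCR}}.
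\end{equation}
The first is needed only for $\Delta>n$, and the second only for the tightness statements in Section V.

\section{Online Policy for a General Metric Space}

In this section, we arrange clusters of states in a tree and define a distribution on its leaves as a function of $w_t$. We then bound the cost of following this distribution.

\subsection{The Cluster Tree}

Let $\rho_j=8^j/2$, and let $L=\lceil\log_8(2\Delta)\rceil\ge1$ be the first index with $\rho_L\ge\Delta$. For each $j=0,\ldots,L$, we partition $X$ into \emph{level-$j$ clusters} as follows. Among the points not yet covered, choose a point $z$ that maximizes $|B(z,\rho_j/2)|$, where the ball is taken in all of $X$. Form a cluster $P$ from the uncovered points of $B(z,\rho_j)$, and repeat. We call $z_P=z$ the center of $P$, and we set $\nu(P)=|B(z_P,\rho_j/2)|$.

Level-$j$ clusters have diameter at most $2\rho_j$, and their centers are more than $\rho_j$ apart. The greedy choice ensures that
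\begin{equation}\label{greedy}
|B(x,\rho_j/2)|\le\nu(P),\qquad\text{for all }x\in P.
\end{equation}
The level-$0$ clusters are singletons, and the only level-$L$ cluster is $X$. Partitions at different levels need not be nested.

\begin{definition}
A \emph{node at level $j$} is a sequence $v=(P_L,\ldots,P_j)$, where $P_i$ is a level-$i$ cluster and $d(P_i,P_{i+1})\le\rho_i$ for $j\le i<L$. The parent of a node is obtained by removing its last cluster. The resulting tree is the \emph{cluster tree}. Its root is $o=(X)$. Its leaves are the nodes $\ell$ at level $0$, and $x_\ell$ denotes the single point in the last cluster of $\ell$.
\end{definition}

A system of \emph{weights} assigns a number $\theta_u>0$ to each node $u\ne o$, so that the weights of the children of any node sum to at most $1$. We write $\ell_j$ for the level-$j$ ancestor of a leaf $\ell$, with $\ell_0=\ell$.

\begin{lemma}\label{tree}
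The cluster tree has the following properties.
\begin{itemize}
\item[(i)] If two leaves $\ell,\ell'$ have a common ancestor at level $j$, then $d(x_\ell,x_{\ell'})\le3\rho_j$.
\item[(ii)] There are weights such that $\prod_{j=0}^{L-1}\theta_{\ell_j}\ge n^{-2}$ for every leaf $\ell$.
\end{itemize}
\end{lemma}

\begin{IEEEproof}
Along any node, every point of $P_i$ is within $3\rho_i$ of $P_{i+1}$. Hence $d(x_\ell,P_j)\le3\sum_{i<j}\rho_i\le\frac37\rho_j$. Since $P_j$ has diameter at most $2\rho_j$, part (i) follows.

For part (ii), give the node $u=(P_L,\ldots,P_j)$ the weight $\theta_u=\nu(P_j)/\nu(P_{j+2})$, where $\nu(P_{L+1})$ stands for $n$. Fix a parent $(P_L,\ldots,P_{j+1})$, and let $P$ range over the last clusters of its children. The balls $B(z_P,\rho_j/2)$ are disjoint, so the weights sum to at most $1$ when $j=L-1$.

If $j\le L-2$, pick $x\in P_{j+2}$ with $d(x,P_{j+1})\le\rho_{j+1}$. Every point of these balls is within $\frac52\rho_j$ of $P_{j+1}$, so its distance from $x$ is at most
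\[
\tfrac52\rho_j+3\rho_{j+1}\le32\rho_j=\rho_{j+2}/2 .
\]
By (\ref{greedy}), $\sum_P\nu(P)\le\nu(P_{j+2})$, as required. Finally, the product of the weights along a leaf telescopes to $\nu(P_0)\nu(P_1)/(n\,\nu(P_L))\ge n^{-2}$.
\end{IEEEproof}

The products in part (ii) sum to at most $1$ over the leaves. The tree therefore has at most $n^2$ leaves.

\subsection{Penalized Work Function Policy}

Each node chooses among its children by the smoothed minimum described in the next lemma.

\begin{lemma}\label{softmin}
Let $a>0$, and let $\theta_1,\ldots,\theta_k>0$ satisfy $\sum_i\theta_i\le1$. There are a concave, continuously differentiable function $S:\R^k\to\R$ and a Lipschitz function $\Xi:\R^k\to[-1,1]$ with the following properties.
\begin{itemize}
\item[(i)] The gradient $q(f)=\nabla S(f)$ is a probability vector, and it is Lipschitz in $f$.
\item[(ii)] We have $\min_if_i\le S(f)\le\min_if_i+a$. If $q_i(f)>0$, then $f_i\le\min_{i'}f_{i'}+a$.
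\item[(iii)] Along any Lipschitz path $f(s)$ with nondecreasing coordinates, for almost every $s$,
\begin{equation}\label{stability}
\|\dot q\|_1\le\frac4a\sum_i\ln\Big(\frac e{\theta_i}\Big)\,q_i\dot f_i+2\dot\Xi .
\end{equation}
\end{itemize}
\end{lemma}

The proof is given in Appendix A. The policy is specified by a system of weights and by penalty slopes $\lambda_0,\ldots,\lambda_{L-1}$, which are subject to the following condition.

\begin{assumption}\label{slopes}
The slopes are positive, $\sum_j\lambda_j\le1$, and $\lambda_{j-1}\le2\lambda_j$ for $1\le j<L$.
\end{assumption}

Put $a_j=\lambda_j\rho_j/16$. Assumption \ref{slopes} gives $a_{j-1}\le a_j/4$, and so
\begin{equation}\label{errors}
\sum_{i\le j}a_i\le\frac43a_j=\frac{\lambda_j\rho_j}{12}.
\end{equation}
For a node $v=(P_L,\ldots,P_j)$ and any function $w:X\to\R$, define
\[
g_v(x)=\sum_{i=j}^{L-1}\lambda_i\,d(x,P_i),\qquad m_v(w)=\min_{x\in X}\{w(x)+g_v(x)\}.
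\]
Each penalty $g_v$ is $1$-Lipschitz, and $g_o=0$.

We compute values $F_v$ from the leaves upward. For a leaf, $F_\ell=m_\ell(w)$. For a node $v$ at level $j+1$, we apply Lemma \ref{softmin} with $a=a_j$ and with the weights of the children of $v$. We let $F_v$, $q^v$ and $\Xi_v$ be the values of $S$, $q$ and $\Xi$ at the vector of the children's values. We then compute probabilities from the root downward, by setting $p_o=1$ and $p_u=p_vq^v_u$ for each child $u$ of $v$.

The function $S$ is concave and nondecreasing. Hence $F_o$ is a concave function of the leaf values, and the chain rule gives $\partial F_o/\partial F_\ell=p_\ell$.

Give length $12\rho_j$ to the edge between a level-$j$ node and its parent. By Lemma \ref{tree}(i), the tree distance between two leaves $\ell,\ell'$ is at least $d(x_\ell,x_{\ell'})$.

\begin{definition}\label{policy}
[Penalized Work Function Policy] Let $p(t)$ be the probabilities computed from $w=w_t$. The policy maintains a random leaf $\ell(t)$ with law $p(t)$, and it occupies the state $x_{\ell(t)}$ at each time $t\ge1$. It draws $\ell(t)$ given $\ell(t-1)$ from a coupling of $p(t-1)$ and $p(t)$ that minimizes the expected tree distance.
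\end{definition}

By the formula for transportation cost on a tree, this expected distance equals
\begin{equation}\label{transport}
12\sum_{j=0}^{L-1}\rho_j\sum_{u\text{ at level }j}|p_u(t)-p_u(t-1)|.
\end{equation}

\subsection{Competitive Ratio of the Policy}

The minimum defining $m_\ell(w)$ ranges over all of $X$, and for a general leaf it may be attained far from $x_\ell$. The next lemma shows that this never happens for a leaf that the policy uses.

\begin{lemma}\label{localization}
Let Assumption \ref{slopes} hold, and let $p$ be computed from an arbitrary function $w:X\to\R$. If $p_\ell>0$, then $x_\ell$ is the unique minimizer of $w+g_\ell$. Moreover, $\min w\le F_o\le\min w+\Delta$.
\end{lemma}

\begin{IEEEproof}
Let $M_v$ be the minimum of $m_\ell$ over the leaves below $v$. Penalties increase down the tree, so $m_v\le M_v$. Lemma \ref{softmin}(ii) and induction on the level give
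\begin{equation}\label{sandwich}
M_v\le F_v\le M_v+\sum_{i<j}a_i,\qquad\text{for }v\text{ at level }j.
\end{equation}

We show from the root downward that $M_v=m_v$ whenever $p_v>0$. At the root, take a minimizer $x$ of $w$. The clusters containing $x$ form a leaf whose penalty vanishes at $x$. Hence $M_o=m_o=\min w$. The bounds on $F_o$ now follow from (\ref{errors}), (\ref{sandwich}) and $\rho_{L-1}<\Delta$.

Next let $u=(P_L,\ldots,P_j)$ have $p_u>0$, and suppose that its parent $v$ satisfies $M_v=m_v$. Since $q^v_u>0$, Lemma \ref{softmin}(ii) together with (\ref{sandwich}) and (\ref{errors}) yields
\[
m_u\le F_u\le M_v+\sum_{i\le j}a_i\le m_v+\frac{\lambda_j\rho_j}{12}.
\]
Let $x$ be any minimizer of $w+g_u$. Then
\[
m_u=w(x)+g_v(x)+\lambda_jd(x,P_j)\ge m_v+\lambda_jd(x,P_j).
\]
Comparing the two relations gives $d(x,P_j)\le\rho_j/12$.

If $j\ge1$, this distance is less than $\rho_{j-1}$. We may therefore extend $u$ to a leaf by appending the clusters that contain $x$. The added penalties vanish at $x$, so $M_u=m_u$. If $j=0$, the distance is less than $1$, and $x$ is the point of $P_0$.
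\end{IEEEproof}

\begin{theorem}\label{general}
Let Assumption \ref{slopes} hold, and define
\[
\Lambda=\max_\ell\sum_{j=0}^{L-1}\frac{\ln(e/\theta_{\ell_j})}{\lambda_j}.
\]
The expected service cost of the policy in Definition \ref{policy} is at most $\OPT+\Delta$. Its expected movement cost is at most $1400\,\Lambda\,(\OPT+\Delta)$.
\end{theorem}

\begin{IEEEproof}
For $s\in[t-1,t]$, compute all quantities from the function $w_{t-1}+(s-t+1)c_t$. By (\ref{invariance}), the leaf values at $s=t$ equal those computed from $w_t$. The leaf values thus form a nondecreasing Lipschitz path on $[0,T]$. It follows that every $F_v$ is nondecreasing and Lipschitz, and that $q^v$, $p_v$ and $\Xi_v$ are Lipschitz. By Lemma \ref{localization},
\begin{equation}\label{total}
\int_0^T\sum_\ell p_\ell\dot F_\ell\,ds=F_o(T)-F_o(0)\le\OPT+\Delta .
\end{equation}

We start with the service cost. If $p_\ell(t)>0$, then Lemma \ref{localization} applied to $w_{t-1}+c_t$ gives
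\[
F_\ell(t)=w_{t-1}(x_\ell)+c_t(x_\ell)+g_\ell(x_\ell)\ge F_\ell(t-1)+c_t(x_\ell).
\]
By concavity of $F_o$ in the leaf values,
\[
F_o(t)-F_o(t-1)\ge\sum_\ell p_\ell(t)\big(F_\ell(t)-F_\ell(t-1)\big)\ge\sum_\ell p_\ell(t)\,c_t(x_\ell).
\]
Summing over $t$ and using (\ref{total}) proves the first claim.

For the movement cost, define
\[
Y_j=\int_0^T\sum_{u\text{ at level }j}|\dot p_u|\,ds,\qquad
I_j=\int_0^T\sum_\ell\ln\Big(\frac e{\theta_{\ell_j}}\Big)p_\ell\dot F_\ell\,ds,
\]
and note that $Y_L=0$. In the following sums, $u$ ranges over level $j$ and $v$ over level $j+1$. From $p_u=p_vq^v_u$ and (\ref{stability}),
\begin{align*}
\sum_u|\dot p_u|&\le\sum_v|\dot p_v|+\sum_vp_v\|\dot q^v\|_1\\
&\le\sum_v|\dot p_v|+\frac4{a_j}\sum_u\ln\Big(\frac e{\theta_u}\Big)p_u\dot F_u+2\sum_vp_v\dot\Xi_v .
\end{align*}
By the chain rule, $p_u\dot F_u$ is the sum of $p_\ell\dot F_\ell$ over the leaves below $u$. Since $|\Xi_v|\le1$ and $\sum_vp_v=1$, integration by parts gives $\int_0^T\sum_vp_v\dot\Xi_v\,ds\le2+Y_{j+1}$. Hence
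\[
Y_j\le\frac4{a_j}I_j+4+3Y_{j+1}.
\]
Multiply by $\rho_j=\rho_{j+1}/8$ and sum over $j<L$. Using $\sum_{j<L}\rho_j\le\frac87\Delta$ and (\ref{total}), we obtain
\[
\frac58\sum_{j<L}\rho_jY_j\le64\sum_{j<L}\frac{I_j}{\lambda_j}+\frac{32}7\Delta\le64\Lambda(\OPT+\Delta)+\frac{32}7\Delta .
\]
By (\ref{transport}), the expected movement cost is at most $12\sum_j\rho_jY_j+\Delta$, where the last term covers the distance from $x_0$ to $x_{\ell(0)}$. This is at most $1229\Lambda(\OPT+\Delta)+89\Delta$. The second claim follows because $\Lambda\ge1$.
\end{IEEEproof}

\begin{theorem}\label{upper}
Every $n$-point metric space of aspect ratio $\Delta$ satisfies
\[
\mathcal R(X)=O\big(\log(2\Delta)\cdot\log(n\Delta)\big).
\]
\end{theorem}

\begin{IEEEproof}
Take $\lambda_j=1/L$ and the weights of Lemma \ref{tree}(ii). Then $\Lambda\le L(L+2\ln n)$, and Theorem \ref{general} applies.
\end{IEEEproof}

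The factor $\log(2\Delta)$ is the price of sharing a total slope of $1$ among $L$ scales. In the next section, we show that this price cannot be avoided.

\section{Lower Bound for a Given Aspect Ratio}

We describe the hard inputs by random sequences of requested sets. Each sequence carries potentials and charges that certify its cost to an online policy.

\begin{definition}\label{traversal}
[Traversal] Let $G$ be a connected unweighted graph with terminals $x^-,x^+$ at distance $D\ge2$. A \emph{traversal} of $G$ is defined on a finite probability space with a filtration $(\mathcal F_i)$, where $\mathcal F_0$ is trivial. It consists of a stopping time $N\ge1$, adapted nonempty vertex sets $Q_0=\{x^-\},Q_1,\ldots,Q_N=\{x^+\}$, adapted potentials $\Phi_i:Q_i\to\R$, and adapted charges $\alpha_i\in[0,1/2]$ for $i<N$. We require the following.
\begin{itemize}
\item[(a)] For every outcome, there are points $y_i\in Q_i$ with $\sum_{i<N}d(y_i,y_{i+1})\le D$.
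\item[(b)] Each $\Phi_i$ is $1$-Lipschitz, $|\Phi_i|\le D/6$, and $\Phi_0=\Phi_N=0$.
\item[(c)] Whenever $i<N$ and $x\in Q_i$,
\[
\E\Big[\min\Big\{\frac D2,\ \min_{y\in Q_{i+1}}\big(d(x,y)+\Phi_{i+1}(y)\big)\Big\}\ \Big|\ \mathcal F_i\Big]\ge\Phi_i(x)+\alpha_i .
\]
\end{itemize}
The \emph{value} of the traversal is $A=\E\sum_{i<N}\alpha_i$.
\end{definition}

The cap $D/2$ in (c) plays the role of the escape price in \cite{BCR}. It allows the inequality to survive when $G$ is placed inside a larger graph.

\begin{lemma}\label{yao}
If $G$ has a traversal of value $A$, then $\mathcal R(G)\ge A/(2D)$.
\end{lemma}

\begin{IEEEproof}
Start at $x^-$ and present the tasks $2d(\cdot,Q_i)$ for $i=0,\ldots,N$. Suppose that a policy serves task $i$ at $x_i$, and let $\hat x_i$ be a nearest point of $Q_i$, with ties broken in a fixed order. By the triangle inequality, the cost of the policy is at least $\sum_{i<N}d(\hat x_i,\hat x_{i+1})$. Condition on the random bits of the policy, so that $\hat x_i$ is adapted. Summing (c) and using $\Phi_0=\Phi_N=0$ shows that the expected cost is at least $A$.

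Repeat this input $k$ times independently. The policy pays at least $kA$ in expectation. By (a), $\OPT\le2kD$ for every outcome, including the returns to $x^-$. Averaging the competitive inequality over the input and letting $k\to\infty$ completes the proof.
\end{IEEEproof}

Fix an integer $K\ge1$. Given $G$, form a \emph{branch} by joining three copies of $G$ in series at their terminals. Let $G'$ consist of $2^K$ branches joined in parallel at their ends. The terminals of $G'$ are at distance $3D$. The next lemma shows that the value can be more than tripled.

\begin{lemma}\label{amplify}
Let $\kappa=2D/3$. If $G$ has a traversal of value $A\ge64K\kappa$, then $G'$ has a traversal of value at least
\[
3A+\tfrac18\sqrt{K\kappa A}.
\]
\end{lemma}

The proof is given in Appendix B. We can now determine the competitive ratio for all values of the two parameters.

\begin{theorem}\label{main}
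For all $n\ge2$ and $\Delta\ge2$,
\[
\mathcal R(n,\Delta)=\Theta\big(\log n\cdot\log\min\{n,\Delta\}\big).
\]
\end{theorem}

\begin{IEEEproof}
The upper bound follows from Theorem \ref{upper} when $\Delta\le n$, and from (\ref{known}) otherwise. For the lower bound, monotonicity lets us assume $\Delta\le n$. Since $\mathcal R(n,\Delta)\ge1$, we may also assume $n\ge2^{344}$. Put
\[
J=\Big\lfloor\frac14\log_3\frac\Delta2\Big\rfloor,\qquad K=\Big\lfloor\frac{\log_2n}{172+3J}\Big\rfloor .
\]
We have $3J\le\frac12\log_2n$, so $K\ge1$ and $K=\Omega(\log n/(1+J))$.

Let $G_0$ have two terminals and $2^{171K}$ middle vertices, each adjacent to both terminals. Thus $D_0=2$. Request $\{x^-\}$ and then all middle vertices. Next, $171K$ times, replace the requested set by a uniformly random half of it. Finally, request $\{x^+\}$. Use zero potentials, charge $1/2$ for each halving step, and charge $0$ for the other two steps. A halving step removes a given point with probability $1/2$, and the capped minimum in (c) then equals $1$. This is therefore a traversal of value $A_0=171K/2$.

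Let $G_{j+1}=G_j'$, so that $D_j=2\cdot3^j$. Write $r_j=A_j/\kappa_j$, where $\kappa_j=2D_j/3$. We have $r_0\ge64K$. Lemma \ref{amplify} applies inductively and gives
\[
r_{j+1}\ge r_j+\frac{\sqrt{Kr_j}}{24}\ge\Big(\sqrt{r_j}+\frac{\sqrt K}{50}\Big)^2 .
\]
Hence $r_J\ge K(8+J/50)^2$.

The graph $G_J$ has at most $2^{172K}(3\cdot2^K)^J\le2^{K(172+3J)}\le n$ vertices. Every vertex lies on a shortest path between the terminals, so the diameter is $2\cdot3^J\le\Delta$. By Lemma \ref{yao},
\[
\mathcal R(G_J)\ge\frac{r_J}3=\Omega\big((1+J)\log n\big)=\Omega(\log n\cdot\log\Delta).
\]
\end{IEEEproof}

In particular, the ratio $\Omega(\log^2n)$ can occur only when $\Delta=n^{\Omega(1)}$. If $\Delta$ is polylogarithmic in $n$, the ratio is $O(\log n\cdot\log\log n)$.

\section{Examples and Discussion}

Equal slopes are wasteful when most of the entropy of a space lies at a few scales. Let $N_j$ be the largest number of points that lie in one ball of radius $10\rho_j$ and are pairwise more than $\rho_j$ apart. The following bound has the form of Dudley's entropy sum (cf.\ \cite{Talagrand}).

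\begin{theorem}\label{entropy}
Every finite metric space satisfies
\[
\mathcal R(X)=O\bigg(\Big(\sum_{j=0}^{L-1}\sqrt{\ln(eN_j)}\Big)^2\bigg).
\]
\end{theorem}

\begin{IEEEproof}
Consider a node with last cluster $P_{j+1}$. The centers of the last clusters of its children lie within $2\rho_j+\rho_{j+1}=10\rho_j$ of the center of $P_{j+1}$. The node thus has at most $N_j$ children, and we may give each of them weight $1/N_j$.

Put $\eta_j=\sqrt{\ln(eN_j)}$ and $\omega_j=\sum_{i\le j}2^{i-j}\eta_i$. Then $\omega_j\ge\eta_j$, $\omega_{j-1}\le2\omega_j$ and $\sum_j\omega_j\le2\sum_j\eta_j$. The slopes $\lambda_j=\omega_j/\sum_i\omega_i$ satisfy Assumption \ref{slopes}, and
\[
\Lambda=\Big(\sum_i\omega_i\Big)\sum_j\frac{\eta_j^2}{\omega_j}\le2\Big(\sum_j\eta_j\Big)^2 .
\]
Theorem \ref{general} gives the result.
\end{IEEEproof}

\begin{theorem}\label{examples}
The following bounds hold.
\begin{itemize}
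\item[(a)] The Hamming cube $\{0,1\}^m$ has competitive ratio $\Theta(m)$.
\item[(b)] A connected unweighted graph of diameter $\Delta$ and maximum degree $\delta\ge2$ has competitive ratio $O(\Delta\log\delta)$. If $\Delta\log\delta=O(\log n)$, the ratio is $\Theta(\log n)$.
\end{itemize}
\end{theorem}

\begin{IEEEproof}
The lower bounds follow from (\ref{known}). For the upper bounds, we bound $N_j$ by the largest size of a ball of radius $r=10\rho_j=5\cdot8^j$.

In the cube, a ball of radius $r\le m$ has at most $(em/r)^r$ points. Since $1+\ln y\le2\sqrt y$ for $y\ge1$,
\[
\ln(eN_j)\le2r\ln(em/r)\le4m\sqrt{r/m}.
\]
The square roots of these bounds form a geometric series with sum $O(\sqrt m)$. At most two indices $j<L$ have $r>m$, and $N_j\le2^m$ for both. Theorem \ref{entropy} proves (a).

In part (b), a ball of radius $r$ has at most $\delta^{r+1}$ points. Hence $\ln(eN_j)=O(\rho_j\log\delta)$, and the sum in Theorem \ref{entropy} is $O(\sqrt{\Delta\log\delta})$.
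\end{IEEEproof}

Part (b) determines the ratio for bounded-degree expanders, whose diameter is $O(\log n)$. It also covers the permutations of $m$ items when any transposition costs one unit. There $\Delta=m-1$ and $\delta=\binom m2$, so the ratio is $\Theta(m\log m)$.

Expanders are among the worst spaces for tree embeddings. Theorem \ref{examples} shows that, up to a constant factor, they are among the easiest spaces for metrical task systems. Thus a large embedding distortion does not by itself make the online problem harder.

\section{Conclusion}

We determined the worst-case randomized competitive ratio of metrical task systems, up to a constant factor, as a function of the number of states and the aspect ratio. The upper bound comes from a policy that adds weak distance penalties to the work function. The lower bound comes from repeated races among parallel branches. With slopes adapted to the space, the same policy has ratio of optimal order on the Hamming cube and on bounded-degree expanders.

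Our results do not give the ratio of every individual metric space. In particular, we do not claim that the entropy sum in Theorem \ref{entropy} is always tight.

\appendices
\section{Proof of Lemma \ref{softmin}}

Let $h_i=1+2\ln(1/\theta_i)$, and define
\[
\psi_i(z)=\frac{\theta_i}{h_i}\big(e^{h_iz_+}-1\big),\qquad\Psi_i(z)=\int_0^z\psi_i(y)\,dy .
\]
Since $(e^h-1)/h\ge e^{h/2}$ for $h>0$, we have $\psi_i(1)\ge\theta_ie^{h_i/2}>1$. Set
\[
S(f)=\max_{\sigma\in\R}\Big\{\sigma-a\sum_i\Psi_i\Big(\frac{\sigma-f_i}a\Big)\Big\}.
\]
The objective is jointly concave in $(\sigma,f)$, so $S$ is concave. The unique maximizer $\tau=\tau(f)$ solves
\[
\sum_i\psi_i\Big(\frac{\tau-f_i}a\Big)=1,
\]
and hence $\min_if_i<\tau\le\min_if_i+a$. The function $\tau$ is nondecreasing in $f$, and adding a constant to all coordinates of $f$ adds that constant to $\tau$. It is therefore $1$-Lipschitz in the maximum norm.

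Let $z_i=(\tau-f_i)_+/a\in[0,1]$. By the envelope theorem, $\partial S/\partial f_i=q_i=\psi_i(z_i)$, which proves (i). Taking $\sigma=\min_if_i$ gives $S\ge\min_if_i$, while $\Psi_i\ge0$ gives $S\le\tau$. Also, $q_i>0$ implies $f_i<\tau$. This proves (ii).

For (iii), define
\[
\Xi=\sum_i\Psi_i(z_i)-\sum_i\theta_iz_i .
\]
Since $0\le\Psi_i(z_i)\le z_iq_i$, both sums lie in $[0,1]$, and so $|\Xi|\le1$. Consider an interior time at which $f$, $\tau$ and all $z_i$ are differentiable. If $z_i=0$, then $\dot z_i=\dot q_i=0$. If $z_i>0$, then
\[
\dot q_i=(h_iq_i+\theta_i)\dot z_i,\qquad a\dot z_i=\dot\tau-\dot f_i .
\]
We have $\sum_i\dot q_i=0$, $\dot\tau\ge0$ and $\dot f_i\ge0$. Therefore
\begin{equation}\label{A1}
\|\dot q\|_1=2\sum_i(-\dot q_i)_+\le\frac2a\sum_ih_iq_i\dot f_i+\frac2a\sum_{i:z_i>0}\theta_i\dot f_i .
\end{equation}
Using $\sum_i\theta_i\le1$ and $\tau=S+a\sum_i\Psi_i(z_i)$, we bound the last sum as follows:
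\[
\sum_{i:z_i>0}\theta_i\dot f_i\le\dot\tau-a\sum_i\theta_i\dot z_i=\dot S+a\dot\Xi=\sum_iq_i\dot f_i+a\dot\Xi .
\]
Substituting in (\ref{A1}) and noting that $h_i+1=2\ln(e/\theta_i)$ gives (\ref{stability}). \hfill$\blacksquare$

\section{Proof of Lemma \ref{amplify}}

We first construct the new traversal, then verify Definition \ref{traversal}, and finally bound its value. Put $\gamma=\sqrt{\kappa A/K}$. The hypothesis $A\ge64K\kappa$ implies
\begin{equation}\label{gamma}
8\kappa\le\gamma\le A/8 .
\end{equation}

For $k=1,2,3$, let $\pi_k:G'\to G$ act as the identity on the $k$-th copy in each branch, send the earlier copies to $x^-$, and send the later copies to $x^+$. Each $\pi_k$ maps edges to edges or single vertices, so it is $1$-Lipschitz. A path between the middle copies of two different branches passes through a terminal of $G'$, so it has length at least $2D$.

A \emph{history} is an initial part of an outcome of the given traversal, that is, an atom of some $\mathcal F_i$ with $i\le N$. It is \emph{finished} if $i=N$. To \emph{advance} an unfinished history means to draw its next step from its conditional law, using fresh randomness. The \emph{score} of a history is the conditional expectation of its remaining charges.

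\subsection{Construction}

There are three stages. In the first, we run one traversal of $G$ simultaneously in the first copies of all branches. We request the union of the copies of $Q_i$, use the potential $\Phi_i\circ\pi_1$, and keep the original charges.

The second stage takes place in the middle copies. It begins with all $2^K$ branches alive and sharing the initial history of a new traversal. We hold $K$ races, each of which eliminates half of the live branches. The single remaining branch then completes its history, with the original potentials and charges. In the third stage, this branch runs a new traversal in its last copy.

At the start of a race, we split the live branches into two equal \emph{sides}. Each side receives its own copy of the current history. During the race, each branch requests the current set of its side's history. The potential on a side is the potential of its history, composed with $\pi_2$, plus an \emph{offset} that is initially zero. The race proceeds in rounds, as follows.
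\begin{enumerate}
\item A fair coin makes one side active. Its offset becomes $\kappa/2$, and the offset of the other side becomes $-\kappa/2$. This step leaves the request unchanged and has charge $0$.
\item The active history advances by one step. If the original charge of that step is $\alpha$, its new charge is $\alpha/2$. At the same time, an independent coin causes a \emph{reset} with probability $\alpha/\kappa$, which sets both offsets to zero. This probability is valid because $\alpha\le1/2$ and $\kappa\ge4/3$.
\item Step 2 is repeated until a reset occurs or the active history finishes. If it finishes without a reset, we call the round \emph{incomplete}, and we redefine the score of that side to be $-\kappa$.
\end{enumerate}

Let $V_1,V_2$ be the scores after a round. If the active history is finished, the race ends and the other side survives. Otherwise, if $|V_1-V_2|\ge\gamma/2$, the race ends and the side with the larger score survives. In all other cases, a new round begins. At the end of a race, one step of charge $0$ removes the losing side from the request and sets the surviving offset to zero.

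The surviving history is always unfinished, and its score is $\max\{V_1,V_2\}$. Every round advances a history at least once, so the construction has finitely many outcomes.

\subsection{Verification of the Conditions}

Up to repetitions, the requests in the final surviving branch form three complete outcomes of the given traversal. This proves (a).

The new potentials are bounded in absolute value by $D/6+\kappa/2=D/2=(3D)/6$, and they vanish at the ends of each stage. They are $1$-Lipschitz outside the races and within each side, because the maps $\pi_k$ are $1$-Lipschitz. Across two sides, the potentials differ by at most $D$ and the distance is at least $2D$. This proves (b).

The cap in condition (c) is now $3D/2$. Outside the races, (c) follows by applying $\pi_k$. Consider a step of type 1 or 2 and a currently requested point $x$. Let $Q^+$, $\Phi^+$ and $b^+$ be the set, the original potential and the offset of the side of $x$ after this step. The capped minimum in (c) is at least
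\begin{equation}\label{ownside}
b^++\min\Big\{\frac D2,\ \min_{y\in Q^+}\big(d_G(\pi_2(x),y)+\Phi^+(y)\big)\Big\}.
\end{equation}
Indeed, (\ref{ownside}) is a lower bound for every choice on the side of $x$. It is also at most $5D/6$, whereas the cap and every choice on the other side are at least $2D-D/2=3D/2$.

If the history of this side does not advance, then (b) shows that the minimum in (\ref{ownside}) equals the original potential at $\pi_2(x)$. Since the offsets in step 1 have mean zero, (c) holds for that step.

In step 2, the inactive offset increases by $\alpha/2$ in expectation, which proves (c) on the inactive side. On the active side, condition (c) for $G$ gives an expected gain of at least $\alpha$, and the offset decreases by $\alpha/2$ in expectation. The net gain is again at least $\alpha/2$.

In the step that ends a race, the surviving offset changes from $0$ or $-\kappa/2$ to $0$, so (c) holds on that side. For a point on the losing side, the capped minimum is $3D/2$, which exceeds its potential.

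\subsection{Value of the Traversal}

The first and third stages have value $A$ each. We show that the second stage has value at least $A+\frac18\sqrt{K\kappa A}$.

Consider one round, conditioned on the past and on the choice of the active side. Let $C$ be the sum of the original charges used in the round, and let $\xi$ be the change in the score of the active side. The round contains at most one reset, and each step causes one with conditional probability $\alpha/\kappa$. Hence the probability of a reset is $\E C/\kappa$. Without the special rule for incomplete rounds, the score would decrease by $\E C$ in expectation. Writing $\epsilon$ for the probability that the round is incomplete, we obtain
\begin{equation}\label{round}
\E C=\kappa(1-\epsilon),\qquad\E\xi=-\E C-\kappa\epsilon=-\kappa .
\end{equation}

Put $\bar V=(V_1+V_2)/2$ and $Z=V_1-V_2$. When $k$ races remain, counting the current one, we use the function
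\[
U_k(V_1,V_2)=\bar V+\varphi(Z)+\Gamma_k(\bar V),
\]
where
\[
\varphi(z)=\begin{cases}z^2/(4\gamma),&|z|\le\gamma,\\ |z|/2-\gamma/4,&|z|\ge\gamma,\end{cases}
\qquad
\Gamma_k(y)=\min\Big\{\frac{3k\gamma}{16},\ \frac{\kappa}{2\gamma}(y-\gamma)\Big\}.
\]

We first bound the change of $U_k$ in one round. The round changes $\bar V$ by $\xi/2$. It changes $Z$ by $\xi$ or $-\xi$, according to the active side. The side is chosen by a fair coin, so by (\ref{round}) the change in $Z$ has mean zero.

At the start of the round, $|Z|<\gamma/2$. The function $\varphi$ is convex, and $\varphi''=1/(2\gamma)$ on $(-\gamma,\gamma)$. Thus, for every real $y$,
\[
\varphi(Z+y)-\varphi(Z)-\varphi'(Z)y\ge\chi(|y|),\qquad
\chi(r)=\int_0^r\frac{\min\{s,\gamma/2\}}{2\gamma}\,ds .
\]
The function $\chi$ is convex with $\chi(0)=0$, and (\ref{gamma}) gives $\chi(\kappa)=\kappa^2/(4\gamma)$. Since $\E|\xi|\ge\kappa$, the expected increase of $\varphi(Z)$ is at least
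\[
\E\chi(|\xi|)\ge\chi(\E|\xi|)\ge\frac{\chi(\kappa)}\kappa\,\E|\xi|=\frac\kappa{4\gamma}\E|\xi| .
\]
The term $\Gamma_k(\bar V)$ decreases by at most $\frac\kappa{2\gamma}\cdot\frac{|\xi|}2$, so its expected loss is covered by this increase. It follows that $U_k$ decreases by at most $\kappa/2$ in expectation.

By (\ref{round}), the expected new charge of the round is $\E C/2=\kappa/2-\kappa\epsilon/2$. Therefore
\begin{equation}\label{submartingale}
U_k+(\text{charges collected in this stage})+\frac\kappa2\,(\text{number of incomplete rounds})
\end{equation}
does not decrease in expectation during a round.

We next show that (\ref{submartingale}) does not decrease at the end of a race. Let $V=\bar V+|Z|/2$ be the surviving score. We need $U_k(V_1,V_2)\le U_{k-1}(V,V)$. If $|Z|\ge\gamma/2$, this follows from
\[
\frac{|Z|}2-\varphi(Z)\ge\frac{3\gamma}{16},\qquad\Gamma_k(\bar V)\le\Gamma_{k-1}(V)+\frac{3\gamma}{16}.
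\]
If $|Z|<\gamma/2$, then one history has finished, so $\bar V\le V<\gamma/2$. In this case
\[
\Gamma_k(\bar V)\le\frac\kappa{2\gamma}(V-\gamma)=\Gamma_{k-1}(V),
\]
and the claim follows from $\varphi(Z)\le|Z|/2$.

Each race has at most one incomplete round. After the last race, the remaining expected charge is the surviving score $V$, and $V\ge U_0(V,V)$. The process is finite, so the second stage has value at least
\[
U_K(A,A)-\frac{K\kappa}2=A+\min\Big\{\frac{3K\gamma}{16},\ \frac{\kappa(A-\gamma)}{2\gamma}\Big\}-\frac{K\kappa}2 .
\]
Finally, $K\gamma=\kappa A/\gamma=\sqrt{K\kappa A}$. By (\ref{gamma}), the minimum equals $\frac3{16}K\gamma$, and $K\kappa/2\le\frac1{16}K\gamma$. The second stage thus has value at least $A+\frac18\sqrt{K\kappa A}$. \hfill$\blacksquare$

\begin{thebibliography}{12}

\bibitem{BLS}
A.~Borodin, N.~Linial, and M.~E.~Saks, ``An optimal on-line algorithm for metrical task system,'' \emph{Journal of the ACM}, vol.~39, no.~4, 1992.

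\bibitem{Bartal}
Y.~Bartal, ``Probabilistic approximation of metric spaces and its algorithmic applications,'' in \emph{Proc.\ FOCS}, 1996.

\bibitem{FRT}
J.~Fakcharoenphol, S.~Rao, and K.~Talwar, ``A tight bound on approximating arbitrary metrics by tree metrics,'' \emph{Journal of Computer and System Sciences}, vol.~69, no.~3, 2004.

\bibitem{BBBT}
Y.~Bartal, A.~Blum, C.~Burch, and A.~Tomkins, ``A polylog($n$)-competitive algorithm for metrical task systems,'' in \emph{Proc.\ STOC}, 1997.

\bibitem{FM}
A.~Fiat and M.~Mendel, ``Better algorithms for unfair metrical task systems and applications,'' \emph{SIAM Journal on Computing}, vol.~32, no.~6, 2003.

\bibitem{BCLL}
S.~Bubeck, M.~B.~Cohen, J.~R.~Lee, and Y.~T.~Lee, ``Metrical task systems on trees via mirror descent and unfair gluing,'' \emph{SIAM Journal on Computing}, vol.~50, no.~3, 2021.

\bibitem{CL}
C.~Coester and J.~R.~Lee, ``Pure entropic regularization for metrical task systems,'' \emph{Theory of Computing}, vol.~18, 2022.

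\bibitem{BCR}
S.~Bubeck, C.~Coester, and Y.~Rabani, ``The randomized $k$-server conjecture is false!'' in \emph{Proc.\ STOC}, 2023.

\bibitem{EL}
F.~Ebrahimnejad and J.~R.~Lee, ``Multiscale entropic regularization for MTS on general metric spaces,'' in \emph{Proc.\ ITCS}, 2022.

\bibitem{Talagrand}
M.~Talagrand, \emph{Upper and Lower Bounds for Stochastic Processes}. Springer, 2014.

\bibitem{ABBS}
J.~Abernethy, P.~L.~Bartlett, N.~Buchbinder, and I.~Stanton, ``A regularization approach to metrical task systems,'' in \emph{Proc.\ ALT}, 2010.

\bibitem{BBM}
Y.~Bartal, B.~Bollob\'as, and M.~Mendel, ``Ramsey-type theorems for metric spaces with applications to online problems,'' \emph{Journal of Computer and System Sciences}, vol.~72, no.~5, 2006.

\end{thebibliography}

\end{document}
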